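\documentclass[reqno,a4paper,oneside,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\rr}{\mathbb R}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\sH}{\mathscr H}
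\newcommand{\sI}{\mathscr I}
\newcommand{\sL}{\mathscr L}
\newcommand{\MI}{\mathrm M_{\mathrm I}}
\newcommand{\MII}{\mathrm M_{\mathrm{II}}}
\newcommand{\MK}{\mathrm M_K}
\newcommand{\sD}{\mathsf D}
\newcommand{\sZ}{\mathsf Z}
\newcommand{\sk}{\mathsf k}
\newcommand{\su}{\mathsf u}
\newcommand{\sx}{\mathsf x}
\newcommand{\sy}{\mathsf y}
\newcommand{\sz}{\mathsf z}
\newcommand{\bP}{\mathbf P}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\tho}{\textup{\th}}
\newcommand{\edt}{\textup{\dh}}
\newcommand{\IP}[1]{\langle #1\rangle}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\Sing}{S}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ker}{Ker}

\begin{document}

\title[Unruh state for linearized gravity on Kerr]{The Unruh state for the Maxwell field and linearized gravity on subextreme Kerr spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

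\begin{abstract}
We construct the Unruh state on the algebra of all gauge-invariant observables of the Maxwell potential and of linearized gravity, on every Kerr spacetime with $|a|<M$. We prove that it is Hadamard in the exterior, across the event horizon, and in the interior up to the inner horizon. Its two-point function extends to a bisolution in Lorenz or de Donder gauge with the canonical commutator and the Hadamard wavefront set. The state of H\"afner and Klein for Teukolsky fields is recovered by restriction.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A black hole formed by collapse is expected to leave the surrounding quantum fields in the Unruh state \cite{Unruh}, which has no radiation coming in from infinity and is regular across the event horizon. In the physically most relevant case the background is a Kerr spacetime and the fields are the photon and the graviton. One would like to know that the state exists for these fields and that it is Hadamard, since renormalized observables are otherwise undefined. For fields without gauge freedom, such results were obtained for scalars on Schwarzschild \cite{DMP} and Kerr--de Sitter \cite{Klein} spacetimes, and for massless fermions on Kerr \cite{GHW,HaK}.

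For linear gauge theories the algebra of observables is well understood \cite{FH,HS}, but it is hard to obtain positivity, gauge invariance and the Hadamard condition at the same time. Hadamard states for the Maxwell field exist in great generality \cite{FP,MS}, although these constructions do not produce the Unruh state. For linearized gravity, existence was proved by G\'erard \cite{Gerard} for compact Cauchy surfaces, and recently by G\'erard, Molodyk and Wrochna \cite{GMW} for asymptotically flat vacuum metrics on $\rr^4$. The earlier construction from null infinity in \cite{BDM} covers a subalgebra. As far as we know, no Hadamard state on the full algebra of linearized gravity has been constructed on Kerr, or even on Schwarzschild.

On Kerr one can try to remove the gauge freedom with the Teukolsky scalars \cite{Teukolsky}. Mode sums of this kind go back to Candelas, Chrzanowski and Howard \cite{CCH}, and were developed further in \cite{IZ}; see \cite{CHPT} for the classical Green functions. The closest work to ours is that of H\"afner and Klein \cite{HK}. They quantize a doubled Teukolsky field, select a physical subalgebra, and prove that it carries a Hadamard Unruh state for all $|a|<M$. They leave the passage to electromagnetism and linearized gravity open. Their physical algebra corresponds to certain smearings of just one of the two Teukolsky scalars, see Section~\ref{sec:HK}. In this paper we treat the gauge theories themselves. From \cite{HK} we take the geometric setting, the decay estimates of Millet \cite{Millet} in the form given there, and a Green formula at the past boundary. We do not use their proof of positivity or of the Hadamard property.

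The first difficulty is in the infrared. The canonical variables on the past boundary are $s$-fold antiderivatives of the Teukolsky scalars, where $s$ is the spin, and these could grow polynomially. We show that the relevant moments vanish. On the horizon the reason is that a nonvanishing moment would require a conservation law of the kind found by Aretakis \cite{Aretakis} on extreme horizons, and decay excludes this.

The second difficulty is that the commutator of two arbitrary observables has to be computed at the boundary, while only the Teukolsky scalars are controlled there. We first do this when one of the observables is a smeared Teukolsky scalar. The error for a general observable is then a solution with vanishing Teukolsky scalars. A theorem of Wald \cite{Wald73} identifies it as a change of the black hole parameters, and the conserved charges show that it is zero. Related duality arguments were used for Hertz potentials in \cite{PrW,GHZ}.

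For the Hadamard property in the exterior we give an argument that does not distinguish between trapped and escaping geodesics. The spectral argument of Sahlmann and Verch \cite{SV} applies except at superradiant frequencies. At those, a cylinder on which the equation is elliptic separates the given point from the relevant part of the boundary. The geometry behind this is the known fact that superradiant frequencies are not trapped \cite{DRS,HaK}. In the interior we adapt a cutoff argument from \cite{DMP,Klein,HK}.

Let $s=1$ for the Maxwell potential and $s=2$ for linearized gravity. We write $K$ for the operator of gauge transformations, $\sD$ for the field operator in Lorenz or de Donder gauge, and $G$ for its commutator function. The test sections that define gauge-invariant observables $\hat h(F)$ form a space $\cO$, and these observables generate the algebra $\cA_s$; see Section~\ref{sec:gauge}. Our result is the following.

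\begin{theorem}\label{thm:main}
Let $|a|<M$ and $s\in\{1,2\}$. Let $\cM=\MI\cup\sH_+\cup\MII$ be the Kerr exterior together with the interior up to the inner horizon. The Unruh state $\omega_U$ of Definition~\ref{def:Unruh} is a well-defined quasi-free state on the whole algebra $\cA_s$, and it has the following properties.
\begin{enumerate}
\item It is invariant under the flows of $\partial_t$ and $\partial_\varphi$. The electric charge, respectively the linearized mass and angular momentum, vanish in it.
\item It is Hadamard on $\cM$. More precisely, there is a bidistribution $\Lambda$ with $\omega_U(\hat h(F)\hat h(F'))=\Lambda(F,F')$ for $F,F'\in\cO$, such that
\begin{subequations}\label{eq:main}
\begin{align}
\Lambda(\sD F,F')=\Lambda(F,\sD F')&=0&&\text{for all }F,F',\\
\Lambda(F,F')-\Lambda(F',F)&=\ii(-1)^s\IP{F,GF'}&&\text{for all }F,F',\label{eq:mainccr}\\
\Lambda(Kw,F)=\Lambda(F,Kw)&=0&&\text{for all }w\text{ and all }F\in\cO,\\
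\WF'(\Lambda)&\subset\cN^+\times\cN^+ .
\end{align}
\end{subequations}
\item Its pullback to the physical Teukolsky algebra of \cite{HK} is the state constructed there.
\end{enumerate}
\end{theorem}

Part (2) gives a Hadamard state in the sense of \cite{Gerard,GMW}. It is slightly stronger, because these works require \eqref{eq:mainccr} only on $\cO$.

\subsection{Outlook}
By \eqref{eq:main}, $\Lambda$ has the singularities of the Hadamard parametrix of $\sD$, so point splitting can be applied to it. We do not study its behaviour at the inner horizon, and we do not prove purity or uniqueness. A physical argument that the Unruh state is the generic late-time state has recently been given for scalar fields on Schwarzschild \cite{GMS}; Theorem~\ref{thm:main} provides the candidate limit for gravitons on Kerr. The case $|a|=M$ is outside our method.

\subsection{Structure of the paper}
Section~\ref{sec:Kerr} fixes the geometry. Section~\ref{sec:fields} introduces the two gauge theories and their Teukolsky scalars. The decay estimates and the vanishing of the moments are the subject of Section~\ref{sec:estimates}. In Section~\ref{sec:sympl} we compute the symplectic form at the past boundary. The state is defined in Section~\ref{sec:Unruh}, and its Hadamard property is proved in Section~\ref{sec:Hadamard}.

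\subsection{Preliminaries, notations, and conventions}
As in \cite{HK}, the signature is $(+---)$ and $\hat f(k)=(2\pi)^{-n/2}\int e^{\ii k\cdot x}f(x)\,\dd x$. Wavefront sets refer to this convention, in which $\ii\partial$ has symbol $\xi$. The cones of future and past directed nonzero null covectors are $\cN^\pm$, their union is $\cN$, and $o$ is the zero section.

We write $\Gamma_c$ for smooth compactly supported sections. Between sections, $\IP{\cdot,\cdot}$ is the bilinear pairing given by integration over spacetime, and $A^t$ is the corresponding transpose. Hilbert space products $(\cdot\,|\,\cdot)$ are antilinear in the first argument. For a linear map $A$ we set $\tilde Af=\overline{A\bar f}$. Green operators with superscript $\pm$ propagate into $J^\pm$, and commutator functions are $G=G^--G^+$ and $E=E^--E^+$.

\section{The Kerr spacetime}\label{sec:Kerr}

\subsection{The Kruskal extension and the past boundary}
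Let $\Delta=r^2-2Mr+a^2$, with roots $r_-<r_+$, and let $\zeta=r-\ii a\cos\theta$ and $\varrho^2=|\zeta|^2$. The exterior $\MI=\{r>r_+\}$ carries the metric
\[
g=\frac{\Delta}{\varrho^2}(\dd t-a\sin^2\theta\,\dd\varphi)^2-\frac{\sin^2\theta}{\varrho^2}\big(a\,\dd t-(r^2+a^2)\dd\varphi\big)^2-\frac{\varrho^2}{\Delta}\dd r^2-\varrho^2\dd\theta^2 .
\]
We put
\[
\nu=r_+-M,\qquad \kappa_+=\frac{\nu}{r_+^2+a^2},\qquad \Omega=\frac{a}{r_+^2+a^2},\qquad u=t-r_*,\qquad v=t+r_*,
\]
where $\dd r_*/\dd r=(r^2+a^2)/\Delta$. The functions $U=-e^{-\kappa_+u}$, $V=e^{\kappa_+v}$, $\theta$ and $\varphi_+=\varphi-\Omega t$ extend to coordinates on the Kruskal manifold $\MK=\rr_U\times\rr_V\times\Sp$. In it,
\[
\cM=\{V>0\},\qquad \MI=\{U<0<V\},\qquad \sH=\{V=0\}.
\]
The generators of the null hypersurface $\sH$ have the future directed tangent $\partial_U$. Past null infinity $\sI_-=\rr_v\times\Sp$ is the boundary $1/r=0$ of $\MI$ in ingoing coordinates. Integrals over $\sH$ and $\sI_-$ are taken with $\dd U\,\dd^2\omega$ and $\dd v\,\dd^2\omega$, where $\dd^2\omega$ is the round measure.

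We use the following facts, see \cite[Chapters 3, 4]{ON} and \cite[Appendix C]{GHW}. The spacetime $\MK$ is real analytic and globally hyperbolic. The sets $\{V<0\}$ and $\{U<0\}$ are past sets and $\cM$ is a future set, so the Green operators of $\MK$ restrict to those of $\cM$. On the intersection of $\sH$ with the past of a compact set, $U$ is bounded above. Finally,
\begin{equation}\label{eq:geod}
\text{every null geodesic through a point of $\cM$ meets $\MI$ or $\sH$ in the past.}
\end{equation}

\subsection{Killing fields}
Consider the Killing fields
\[
\sZ_r=(r^2+a^2)\partial_t+a\partial_\varphi,\qquad \sZ_\sH=\partial_t+\Omega\partial_\varphi=\kappa_+(V\partial_V-U\partial_U),
\]
where $r$ is a parameter. For $r_1>r_+$, the field $\sZ_{r_1}$ is future timelike on $\{r=r_1\}$. In particular, $p(\xi)=(\xi(\partial_t),\xi(\partial_\varphi))$ is nonzero for null covectors over $\MI$.

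We call $r_1>r_+$ a \emph{barrier} for $\xi$ if $\xi$ annihilates a constant linear combination of $\partial_t$ and $\partial_\varphi$ that is timelike on all of $\{r=r_1\}$.

\begin{lemma}\label{lem:barrier}
Let $(x,\xi)\in\cN^-$ with $x\in\MI$. If $\xi(\sZ_\sH)\ge0$, there is a barrier $r_1<r(x)$. If $\xi(\partial_t)\ge0$, there is a barrier $r_1>r(x)$.
\end{lemma}

\begin{proof}
The function $e(r)=\xi(\sZ_r)$ is negative at $r(x)$, and each of its zeros in $(r_+,\infty)$ is a barrier. This settles the cases $\xi(\sZ_\sH)>0$ and $\xi(\partial_t)>0$, in which $e(r_+)>0$ and $e(r)\to+\infty$, respectively. If $\xi(\partial_t)=0$, any $r_1>2M$ is a barrier. If $\xi(\sZ_\sH)=0$, any $r_1$ close to $r_+$ is a barrier, because
\[
\varrho^2g(\sZ_\sH,\sZ_\sH)=\Delta(1-a\Omega\sin^2\theta)^2-\Omega^2(r^2-r_+^2)^2\sin^2\theta
\]
and $\Delta$ has a simple zero at $r_+$.
\end{proof}

\subsection{Tetrads and traces}
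The Kinnersley tetrad is
\[
l=\frac{\sZ_r}{\Delta}+\partial_r,\qquad n=\frac{\sZ_r-\Delta\partial_r}{2\varrho^2},\qquad m=\frac1{\sqrt2\,\bar\zeta}\Big(\partial_\theta+\ii a\sin\theta\,\partial_t+\frac{\ii}{\sin\theta}\partial_\varphi\Big).
\]
It is regular on $\{U<0\}$, and $l=\partial_r$ in outgoing coordinates $(u,r,\theta,{}^*\varphi)$. The Kruskal tetrad $(\mathfrak l,\mathfrak n,m)=(-Ul,-U^{-1}n,m)$ is regular on $\MK$. In both cases the axis is covered by the usual phase rotations of $m$. The components of a quantity of boost weight $q$ are related by $\phi^{\rm Kr}=(-U)^q\phi^{\rm Ki}$.

Let $\cB_\varsigma$ be the line bundle of spin and boost weight $\varsigma$, see \cite[Section 2]{HK}. Its dual is $\cB_{-\varsigma}$. The GHP operators are $\tho,\tho',\edt,\edt'$. The \emph{traces} of a weighted scalar are
\[
\phi^\sH=\phi^{\rm Kr}|_\sH,\qquad \phi^\sI=(r\phi^{\rm Ki})|_{\sI_-}.
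\]
We drop the superscripts under integral signs. The Lie derivative $\cL$ along $\partial_t$ acts on traces of boost weight $q$ by
\begin{equation}\label{eq:Lie}
\cL=\partial_v\ \text{ on }\sI_-,\qquad \cL=-\kappa_+(U\partial_U-q)-\Omega\partial_{\varphi_+}\ \text{ on }\sH .
\end{equation}
If $\partial_U$ is counted as lowering $q$ by one, it commutes with $\cL$. Moreover, $\cL$ is skew for the pairing on $\sH$ between weights $q$ and $-1-q$.

\section{The field operators and phase space}\label{sec:fields}

\subsection{The gauge theories}\label{sec:gauge}
Let $V_j$ be the complex bundle of symmetric covariant $j$-tensors. On $V_0$ and $V_1$ we use the bilinear fibre metric induced by $g$. On $V_2$ we use $h^{ab}h'_{ab}-\frac12h^a{}_ah'^b{}_b$. For $s=1$ let
\[
Kw=\dd w,\qquad \delta h=\nabla^ah_a,\qquad (Ph)_b=\nabla^a(\nabla_ah_b-\nabla_bh_a).
\]
For $s=2$ let
\begin{gather*}
(Kw)_{ab}=\nabla_aw_b+\nabla_bw_a,\qquad (\delta h)_b=\nabla^ah_{ab}-\tfrac12\nabla_bh^a{}_a,\\
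(Ph)_{ab}=\square h_{ab}+\nabla_a\nabla_bh^c{}_c-\nabla^c\nabla_ah_{bc}-\nabla^c\nabla_bh_{ac}.
\end{gather*}
In both cases $P^t=P$, $PK=0$ and $K^t=-s\,\delta$. The operators $\sD=P+K\delta$ and $\sD_0=\delta K$ are symmetric and normally hyperbolic, with $\sD K=K\sD_0$ and $\delta\sD=\sD_0\delta$. Their Green operators are $G^\pm$ and $G_0^\pm$. We call $Kw$ \emph{pure gauge}, also when $w$ is a distribution.

\begin{definition}[\cite{FH,HS}]
Let $\cO=\{F\in\Gamma_c(\cM;V_s):\delta F=0\}$ and
\[
\sigma(F,F')=(-1)^s\IP{F,GF'}.
\]
The unital $*$-algebra $\cA_s$ has generators $\hat h(F)$, depending linearly on $F\in\cO$, and relations
\[
\hat h(F)^*=\hat h(\bar F),\qquad \hat h(Pk)=0\ \ (k\in\Gamma_c),\qquad [\hat h(F),\hat h(F')]=\ii\sigma(F,F').
\]
\end{definition}

The factor $(-1)^s$ gives the spatial components the usual sign of the commutator. For $F\in\cO$ we have $\delta G^\pm F=0$. Hence $PG^\pm F=F$, and $GF$ is a space-compact solution of $Ph=0$.

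\subsection{The Teukolsky scalars}
Let $T_\varsigma$ be the Teukolsky operator on $\cB_\varsigma$, normalized to have principal part $\square$. It satisfies $T_\varsigma^t=T_{-\varsigma}$. Its Green operators are $E_\varsigma^\pm$, so that $E_\varsigma^t=-E_{-\varsigma}$. Define $\cT_\pm:\Gamma(V_s)\to\Gamma(\cB_{\pm s})$ by
\[
\begin{aligned}
\cT_+h&=(\dd h)_{lm},&\cT_-h&=\zeta^2(\dd h)_{\bar mn}&&(s=1),\\
\cT_+h&=c\,\dot\Psi_0,&\cT_-h&=c\,\zeta^4\dot\Psi_4&&(s=2).
\end{aligned}
\]
Here $\dot\Psi_0,\dot\Psi_4$ are the linearized extreme Weyl scalars. The real constant $c$ is fixed by requiring that $\cT_+$ have principal part $N^aN^bh_{ab}$, where $N^a=m^a\tho-l^a\edt$. There are differential operators $\cS_\pm$ with \cite{Teukolsky,Wald78}
\begin{equation}\label{eq:SEOT}
T_{\pm s}\cT_\pm=\cS_\pm P,\qquad \cT_\pm K=0 .
\end{equation}
By transposition, $P\cS_\pm^t\Phi=0$ whenever $T_{\mp s}\Phi=0$. We collect the four scalars of a complex field in
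\[
\Psi(h)=(\psi_+,\tilde\psi_+,\psi_-,\tilde\psi_-)=(\cT_+h,\tilde\cT_+h,\cT_-h,\tilde\cT_-h).
\]

\begin{lemma}\label{lem:GF}
\begin{enumerate}
\item If $F\in\cO$, then $\cT_\pm GF=E_{\pm s}\cS_\pm F$.
\item If $f\in\Gamma_c(\cM;\cB_{\mp s})$, then $\cT_\pm^tf\in\cO$ and $\Psi(G\cT_\pm^tf)=\Psi(\cS_\pm^tE_{\mp s}f)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply \eqref{eq:SEOT} to $G^+F$ and $G^-F$. Uniqueness of retarded and advanced solutions gives (1). Next, $\cT_\pm K=0$ gives $\cT^t_\pm f\in\cO$. For $F'\in\cO$, part (1) yields
\[
\IP{F',G\cT_\pm^tf}=-\IP{E_{\pm s}\cS_\pm F',f}=\IP{F',\cS_\pm^tE_{\mp s}f}.
\]
Now let $F'$ run through the ranges of $\cT_\pm^t$ and $\tilde\cT_\pm^t$.
\end{proof}

\subsection{The Teukolsky--Starobinsky identities}
Put $\mu=0$ for $s=1$ and $\mu=3M$ for $s=2$. On $\cB_{-s}$ we consider $R_+=\tho^{2s}$ and $L_+=\bar\zeta^{2s}\edt^{2s}$. On $\cB_s$ we consider $R_-=\bar\zeta^{2s}\tho'^{2s}\zeta^{2s}$ and $L_-=\edt'^{2s}\zeta^{2s}$. The following identities are classical; see \cite[Sections 4.1.3, 4.1.4]{PW}, \cite{WK,BGL} and \cite[Sections 4.5, 4.6]{HK}.

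\begin{proposition}\label{prop:TS}
If $Ph=0$, then
\begin{equation}\label{eq:TS}
R_+\psi_-=L_-\psi_+-\mu\cL\tilde\psi_+,\qquad R_-\psi_+=L_+\psi_-+\mu\cL\tilde\psi_- .
\end{equation}
Furthermore,
\begin{subequations}
\begin{align}
\Psi(\cS_+^t\Phi)&=(0,\;R_+\Phi,\;-\mu\cL\Phi,\;L_+\Phi)&&\text{if }T_{-s}\Phi=0,\label{eq:H+}\\
\Psi(\cS_-^t\Phi)&=(\mu\cL\Phi,\;L_-\Phi,\;0,\;R_-\Phi)&&\text{if }T_{s}\Phi=0.\label{eq:H-}
\end{align}
\end{subequations}
\end{proposition}

In the references, \eqref{eq:H+} and \eqref{eq:H-} are written for the real part of $\cS_\pm^t\Phi$, with an overall constant that depends on conventions. Our form follows by separating the parts linear and antilinear in $\Phi$. The constant is read off from the principal symbols. Up to gauge, $\cS_+^t$ has principal part $(-N)^{\otimes s}$, and $\tilde N^aN_a=-\tho^2$ at that level. So $\tilde\cT_+\cS_+^t$ has principal part $\tho^{2s}$. The GHP prime operation gives the constant in \eqref{eq:H-}.

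In the Kinnersley tetrad,
\[
L_\pm=2^{-s}\sL^\pm_{1-s}\sL^\pm_{2-s}\cdots\sL^\pm_s,\qquad \sL_j^\pm=\partial_\theta\pm\ii\Big(a\sin\theta\,\cL+\frac{\partial_\varphi}{\sin\theta}\Big)+j\cot\theta .
\]
So $L_\pm$ are tangent to both boundaries and commute with $\partial_U$ and $\partial_v$ there. Since $\sL_j^\pm$ has transpose $-\sL^\pm_{1-j}$, they are symmetric for the bilinear pairings on the boundaries. The radial operators satisfy \cite[Section 7.5]{HK}
\begin{equation}\label{eq:Rtrace}
(R_+\phi)^\sI=(2\partial_v)^{2s}\phi^\sI,\qquad (R_-\phi)^\sH=\nu^{2s}\partial_U^{2s}\phi^\sH .
\end{equation}

\subsection{Solutions with vanishing Teukolsky scalars}\label{sec:Wald}
Let $\cC_1$ be spanned by the Coulomb potential. Let $\cC_2$ be the space of linearized Kerr metrics, which for $a=0$ includes all directions of the angular momentum. In ingoing coordinates these are smooth on $\cM$. The aim of this subsection is the following version of Wald's theorem.

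\begin{proposition}\label{prop:rigid}
If $\gamma$ is a real distribution on $\cM$ with $P\gamma=0$ and $\Psi(\gamma)=0$, then $\gamma$ is the sum of an element of $\cC_s$ and a pure gauge term.
\end{proposition}

For $s=2$ we use the prolongation of the Killing equation. For a one-form $w$ put $jw=(w,\dd w)$. There are an analytic connection $\cD$ on $T^*\cM\oplus\Lambda^2T^*\cM$ and an analytic differential operator $A$ such that
\begin{equation}\label{eq:prol}
\cD jw=A(Kw).
\end{equation}
The parallel sections are the $j\sZ$ with $\sZ$ Killing. Since $\cM$ is analytic and simply connected, local Killing fields extend uniquely to $\cM$ \cite{Nomizu}.

\begin{lemma}\label{lem:analytic}
Let $s=2$, let $W\subset\cM$ be a simply connected domain, and let $\gamma$ be a distribution on $W$ with $P\gamma=0$ and $\Psi(\gamma)=0$. Then $\gamma$ is smooth up to gauge. If it is pure gauge on some nonempty open set, it is pure gauge on $W$.
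\end{lemma}

\begin{proof}
In an analytic chart let $\delta_e$ be the Euclidean divergence. Since $\delta_eK$ is elliptic, we can write locally $\gamma=\gamma_1+Kw$ with $\delta_e\gamma_1=0$. We claim that the second order system $(\partial\delta_e,P,\Psi)$ has injective principal symbol at every real $\xi\ne0$.

If $\xi$ is not null, the kernel of the symbol of $P$ is the range of the symbol of $K$. If $\xi=\alpha\bar\alpha$ is null, with $\alpha$ a spinor, the kernel also contains the two transverse traceless polarizations. Their Weyl spinors are $\alpha^4$ and $\bar\alpha^4$. As $\alpha$ is not proportional to both principal spinors, the symbol of $\Psi$ is injective on the span of these polarizations. Finally, the symbol of $\delta_e$ is injective on the range of that of $K$. This proves the claim, and so $\gamma_1$ is analytic. The local fields $w$ differ by smooth fields on overlaps, so a partition of unity gives a smooth representative of $\gamma$.

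Suppose that $\gamma_1$ is analytic on a ball and equals $Kw'$ on an open subset. Then $jw'$ solves the linear analytic system $\cD jw'=A\gamma_1$. It therefore continues analytically along all paths, and $\gamma_1$ is pure gauge on the ball. Thus the set of points near which $\gamma$ is pure gauge is open and closed. The local gauge fields differ by Killing fields, and they can be glued because $W$ is simply connected.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rigid}]
For $s=1$, Maxwell's equations reduce to $\dd(\zeta^2\phi_1)=0$, where $\phi_1$ is the middle component of $\dd\gamma$. So $\dd\gamma$ is a Coulomb field. It is exact, so it has no magnetic charge. The claim follows from $H^1(\cM)=0$.

For $s=2$ we may take $\gamma$ smooth. We use the classification of Wald \cite{Wald73}; see also \cite{AB} and \cite[Section 6]{AHW}. It states that on $\MI$, locally away from the axis and up to gauge, $\gamma$ is a linear combination $\dot g$ of the derivatives of the vacuum Pleba\'nski--Demia\'nski family with respect to mass, angular momentum, NUT parameter $\mathfrak n$ and acceleration $\mathfrak c$. For $a=0$ the rotated copies of these must be included. In that case the solutions modulo gauge form, by Lemma~\ref{lem:analytic}, a finite-dimensional representation of $SO(3)$. It is generated by its axisymmetric elements, so we may assume that no rotated copies occur.

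It remains to exclude $\dot{\mathfrak n}$ and $\dot{\mathfrak c}$. The Pleba\'nski--Demia\'nski metrics can be made regular on either half of the axis by a linear change of $(t,\varphi)$ \cite[Chapter 16]{GP}. Hence there are constant combinations $\sZ_N,\sZ_S$ of $\partial_t,\partial_\varphi$ such that
\[
\dot g_N=\dot g+K(\varphi\sZ_N),\qquad \dot g_S=\dot g+K(\varphi\sZ_S)
\]
are smooth on $\MI\setminus\{\theta=\pi\}$ and $\MI\setminus\{\theta=0\}$, respectively. The difference $\sZ_N-\sZ_S$ measures the Misner string and the conical defect. It is a combination of $\dot{\mathfrak n}\,\partial_t$ and $M\dot{\mathfrak c}\,\partial_\varphi$ with nonzero coefficients.

Both domains are simply connected, so Lemma~\ref{lem:analytic} gives $\gamma-\dot g_N=Kw_N$ and $\gamma-\dot g_S=Kw_S$ on them. On the universal cover of their intersection, $\varphi(\sZ_N-\sZ_S)+w_N-w_S$ is Killing. It is therefore the lift of a global Killing field, and so it is single valued. This forces $\sZ_N=\sZ_S$. Thus $\dot g\in\cC_2$, and Lemma~\ref{lem:analytic} applied to $\gamma-\dot g$ on $\cM$ finishes the proof.
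\end{proof}

The elements of $\cC_s$ are detected by conserved charges. Let $\sZ\in\Ker K$, that is, a constant for $s=1$ and a Killing field for $s=2$. There is a two-form $q_\sZ(h)$, given by a linear differential operator in $h$, which is closed when $Ph=0$. It is $\sZ\,{*}\dd h$ for $s=1$, and the Abbott--Deser form \cite{AD} for $s=2$. Averaging its integrals over the spheres $\{t,r\text{ fixed}\}\subset\MI$ against a test function of $(t,r)$ with integral one defines $\IP{F_\sZ,h}$, with $F_\sZ\in\Gamma_c(\MI;V_s)$.

\begin{lemma}\label{lem:charges}
We have $F_\sZ\in\cO$, $\sigma(F_\sZ,F')=0$ for all $F'\in\cO$, and $\Psi(GF_\sZ)=0$. An element of $\cC_s$ that is annihilated by all $F_\sZ$ is zero.
\end{lemma}

\begin{proof}
For solutions the integral does not depend on the sphere. It vanishes for $Kw$, since $w$ can be changed to be zero near a distant sphere. It also vanishes for the space-compact solution $GF'$. Taking $F'=\cT_\pm^tf$ and $F'=\tilde\cT^t_\pm f$ gives $\Psi(GF_\sZ)=0$. On $\cC_s$ the integrals are nonzero multiples of the electric charge, respectively of the variations of mass and angular momentum.
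\end{proof}

\section{Classical field estimates}\label{sec:estimates}

\subsection{Decay estimates}
The analytic input is contained in the next theorem. Parts (1) and (2) are the time reverse of results of Millet \cite{Millet}, as given in \cite[Section 6.4]{HK}. Part (3) is the conservation law of \cite[Section 7.5]{HK}.

\begin{theorem}[\cite{Millet,HK}]\label{thm:decay}
Let $\varsigma=\pm s$, $f\in\Gamma_c(\MK;\cB_\varsigma)$ and $\phi=E^-_\varsigma f$.
\begin{enumerate}
\item For $R<\infty$ and every derivative $\partial^\alpha$ in outgoing coordinates,
\[
|\partial^\alpha\phi^{\rm Ki}|\le C\IP u^{-2}\quad\text{on }\{U<0,\ r_+\le r\le R,\ u\le0\}.
\]
\item The section $r\phi^{\rm Ki}$ extends smoothly to $\sI_-$. The trace $\phi^\sI$ vanishes for large $v$, and
\[
|\partial_v^j\nabla_\omega^k\phi^\sI|\le C\IP v^{-3/2-\varsigma-|\varsigma|-j}.
\]
\item If $\supp f\subset\cM$, $f'\in\Gamma_c(\cM;\cB_{-\varsigma})$ and $\phi'=E^-_{-\varsigma}f'$, then
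\begin{equation}\label{eq:Green}
\IP{f,E_{-\varsigma}f'}=2(r_+^2+a^2)\int_\sH\phi\,\partial_U\phi'+2\int_{\sI_-}\phi\,\partial_v\phi' .
\end{equation}
\end{enumerate}
\end{theorem}

The cited estimates hold on $\{U<0,\ r>r_+-\epsilon\}$. They apply to any $f\in\Gamma_c(\MK)$, because $\phi$ has smooth data of bounded support on an early spacelike slice of that region. They give pointwise decay at least like $|u|^{-3}$ and boundedness of all derivatives, and (1) follows by interpolation. By the uniform boundedness principle, each constant $C$ is at most a multiple of some norm $\|f\|_{C^m}$ when $f$ is supported in a fixed compact set.

Since $\mathfrak l=-U\partial_r$, part (1) implies
\begin{equation}\label{eq:decayH}
|(U\partial_U)^j\nabla_\omega^k\,\mathfrak l^{\,i}\phi^{\rm Kr}|\le C|U|^{\varsigma+i}(\log|U|)^{-2}\qquad\text{on }\sH\cap\{U\le-2\}.
\end{equation}
If $f$ is supported in $\cM$, then $E_\varsigma f$ and $E_\varsigma^-f$ have the same traces.

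\subsection{Vanishing of the moments}

\begin{proposition}\label{prop:moments}
Let $0\le i<s$, and let $f$ be a test section supported in $\cM$, of $\cB_{-s}$ in the first formula and of $\cB_s$ in the second. Then
\[
\int_\rr U^i(E_{-s}f)^\sH\,\dd U=0,\qquad \int_\rr v^i(E_sf)^\sI\,\dd v=0 .
\]
\end{proposition}

\begin{proof}
\emph{The horizon.} In outgoing coordinates and the Kinnersley tetrad,
\begin{equation}\label{eq:Tout}
-\varrho^2T_{-s}=\Delta\partial_r^2+2\big[(1-s)(r-M)-\sZ_r\big]\partial_r+\mathcal U_r ,
\end{equation}
see \cite[Section 3]{Millet} after time reversal. Here $\mathcal U_r$ is a stationary operator in $(u,\theta,{}^*\varphi)$ with principal part $\partial_\theta^2+(a\sin\theta\,\partial_u+\partial_\varphi/\sin\theta)^2$, and $\partial_r\mathcal U_r$ is of first order.

For the moment allow any $f\in\Gamma_c(\MK;\cB_{-s})$. Let $\phi=E^-_{-s}f$, and put
\[
\phi_j=\mathfrak l^{\,j}\phi^{\rm Kr}|_\sH,\qquad f_j=\mathfrak l^{\,j}(\varrho^2f^{\rm Kr})|_\sH .
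\]
For $U<0$ we have $\phi_j=(-U)^{j-s}\partial_r^j\phi^{\rm Ki}|_{r=r_+}$, and $\sZ_{r_+}=-\nu U\partial_U$ on $\sH$. Differentiate the equation $j$ times in $r$, for $j=0,1$, and restrict it to $r=r_+$. The term with most radial derivatives is
\[
2\nu(1-s+j+U\partial_U)(-U)^{s-j-1}\phi_{j+1}=-2\nu(-U)^{s-j}\partial_U\phi_{j+1}.
\]
We obtain
\begin{equation}\label{eq:transport}
2\nu\,\partial_U\phi_1=P_0\phi_0+f_0,\qquad 2\nu\,\partial_U\phi_2=P_1\phi_1+P'(U\phi_0)+f_1 .
\end{equation}
Here $P_0,P_1,P'$ are polynomials in $U\partial_U$ whose coefficients are differential operators on $\Sp$, and $P'$ has order one. The coefficients of the Teukolsky operator are analytic, so \eqref{eq:transport} holds on all of $\sH$.

Let $P_j^{[i]}$ and $P'^{[i]}$ be obtained by replacing $U\partial_U$ with $-1-i$. Since $\partial_u=\sZ_\sH-\Omega\partial_\varphi$, the operator $P_j^{[i]}$ has principal part
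\[
\partial_\theta^2+\sin^{-2}\theta\,(1-a\Omega\sin^2\theta)^2\partial_{\varphi_+}^2 .
\]
As $a\Omega<1$, it is elliptic on $\Sp$ with real scalar principal symbol, and so it has index zero.

Put $m_i=\int U^i\phi_0\,\dd U$ for $i<s$. By \eqref{eq:decayH}, these integrals converge and the boundary terms below vanish. Integrating the first equation in \eqref{eq:transport} gives
\[
P_0^{[0]}m_0=-\int f_0\,\dd U .
\]
The right-hand side can be any smooth section on $\Sp$. So $P_0^{[0]}$ is surjective, and hence injective. Thus $m_0=0$ whenever $f_0=0$.

Now let $s=2$ and $f_0=0$. The first equation, multiplied by $U$, gives $-2\nu\int\phi_1\,\dd U=P_0^{[1]}m_1$. Inserting this into the integral of the second equation, we find
\[
\Big(\frac1{2\nu}P_1^{[0]}P_0^{[1]}-P'^{[0]}\Big)m_1=\int f_1\,\dd U .
\]
The operator on the left is elliptic of index zero, and the right-hand side is again arbitrary. So this operator is injective. If $f$ is supported in $\cM$, then $f_0=f_1=0$, and both moments vanish.

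\emph{Null infinity.} Let $\Phi=E_sf$. Insert \eqref{eq:H-} into the complex conjugate of the first identity in \eqref{eq:TS}. This gives
\begin{equation}\label{eq:As}
\tilde R_+R_-\Phi=A_s\Phi,\qquad A_s=\tilde L_-L_--\mu^2\cL^2 .
\end{equation}
By Lemma~\ref{lem:GF}, $R_-\Phi=\tilde E_{-s}\tilde\cS_-\cT_-^tf$, so Theorem~\ref{thm:decay}(2) applies to it. Taking traces,
\[
(2\partial_v)^{2s}(R_-\Phi)^\sI=A_s\Phi^\sI .
\]
The moments of order $i<s$ of the left-hand side vanish. On $\sI_-$, the operator $A_s$ is a polynomial in $\partial_v$. Its constant term has the spin-weighted spherical harmonics as eigenfunctions, with eigenvalues $4^{-s}\big((\ell+s)!/(\ell-s)!\big)^2>0$. The claim follows by induction on $i$.
\end{proof}

Let $\partial_U^{-1}$ and $\partial_v^{-1}$ denote the antiderivatives that vanish for large positive arguments. For test sections supported in $\cM$ we define
\begin{equation}\label{eq:xy}
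\sx(f)=\partial_U^{-s}(E_{-s}f)^\sH,\qquad \sy(f)=\partial_v^{-s}(E_sf)^\sI .
\end{equation}
Note that $\sx(f)$ has boost weight zero. By Proposition~\ref{prop:moments}, the $s$ integrations in \eqref{eq:xy} can also be started at $-\infty$. Integrating \eqref{eq:decayH} and Theorem~\ref{thm:decay}(2), we obtain:

\begin{corollary}\label{cor:xy}
For $U\le-2$, $j\ge1$ and $i,k\ge0$,
\[
|\nabla_\omega^k\sx(f)|\le\frac{C}{\log|U|},\qquad |(U\partial_U)^j\nabla_\omega^k\sx(f)|\le\frac{C}{(\log|U|)^2},\qquad |\partial_v^i\nabla_\omega^k\sy(f)|\le C\IP v^{-2}.
\]
For general $f\in\Gamma_c(\MK)$, the same bounds hold for $U\le-2$ and $v\le0$ for the $s$-fold integrals, started at $-\infty$, of the traces of $E^-_{\mp s}f$.
\end{corollary}

\section{Conservation of the symplectic form}\label{sec:sympl}

For every $F\in\Gamma_c(\cM;V_s)$, not necessarily in $\cO$, we define the \emph{boundary data}
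\[
X(F)=\sx(\cS_-F),\qquad Y(F)=\sy(\cS_+F),\qquad \tilde X(F)=\overline{X(\bar F)},\qquad \tilde Y(F)=\overline{Y(\bar F)} .
\]
By \eqref{eq:SEOT}, they vanish on $P\Gamma_c$. For $F\in\cO$, Lemma~\ref{lem:GF} gives $X=\partial_U^{-s}\psi_-^\sH$ and $Y=\partial_v^{-s}\psi_+^\sI$, where $\psi_\pm$ are the scalars of $GF$. Using primes for the data of $F'$, we set
\begin{equation}\label{eq:sigmab}
\sigma_\partial(F,F')=2c_\sH\int_\sH\big(\tilde X\partial_UX'+X\partial_U\tilde X'\big)+2c_\sI\int_{\sI_-}\big(\tilde Y\partial_vY'+Y\partial_v\tilde Y'\big),
\end{equation}
where $c_\sH=(r_+^2+a^2)\nu^{-2s}$ and $c_\sI=4^{-s}$. By Corollary~\ref{cor:xy}, this is a real antisymmetric bidistribution.

\subsection{Teukolsky observables}

\begin{proposition}\label{prop:Tobs}
If $F=\cT_\pm^tf$ with $f\in\Gamma_c(\cM;\cB_{\mp s})$, then $\sigma(F,F')=\sigma_\partial(F,F')$ for all $F'\in\cO$.
\end{proposition}

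\begin{proof}
Let $\Phi=E_{\mp s}f$, and let $\psi'_\pm$ be the scalars of $GF'$. By Lemma~\ref{lem:GF} and \eqref{eq:Green},
\begin{equation}\label{eq:start}
(-1)^s\sigma(F,F')=\IP{f,\psi'_\pm}=2(r_+^2+a^2)\int_\sH\Phi\,\partial_U\psi'_\pm+2\int_{\sI_-}\Phi\,\partial_v\psi'_\pm .
\end{equation}
Take traces in \eqref{eq:TS}, use \eqref{eq:Rtrace}, and integrate $s$ times from $+\infty$. This gives
\begin{equation}\label{eq:TSb}
\nu^{2s}\partial_U^s\psi'_+=L_+X'+\mu\cL\tilde X'\ \text{ on }\sH,\qquad 4^s\partial_v^s\psi'_-=L_-Y'-\mu\cL\tilde Y'\ \text{ on }\sI_- .
\end{equation}
The integrations by parts below produce no boundary terms. On $\sI_-$ this follows from Theorem~\ref{thm:decay}(2) and Corollary~\ref{cor:xy}. On $\sH$, each factor of boost weight $q$ is $O(|U|^q/\log|U|)$ by \eqref{eq:decayH} and Corollary~\ref{cor:xy}, and the boundary terms have total weight zero.

Let $F=\cT_+^tf$. Its data are given by Lemma~\ref{lem:GF}(2) and \eqref{eq:H+}. On $\sI_-$ we have $Y=0$ and $\tilde Y=4^s\partial_v^s\Phi$. Hence
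\[
\int_{\sI_-}\Phi\,\partial_v\psi'_+=\int_{\sI_-}\Phi\,\partial_v^{s+1}Y'=(-1)^s4^{-s}\int_{\sI_-}\tilde Y\partial_vY' .
\]
On $\sH$ put $\Xi=\sx(f)$. Then $\Phi=\partial_U^s\Xi$, $X=-\mu\cL\Xi$ and $\tilde X=L_+\Xi$. Since $L_+$ is symmetric and $\cL$ is skew, \eqref{eq:TSb} gives
\[
\int_\sH\Phi\,\partial_U\psi'_+=\frac{(-1)^s}{\nu^{2s}}\int_\sH\Xi\,\partial_U\big(L_+X'+\mu\cL\tilde X'\big)=\frac{(-1)^s}{\nu^{2s}}\int_\sH\big(\tilde X\partial_UX'+X\partial_U\tilde X'\big).
\]

Now let $F=\cT_-^tf$, and use \eqref{eq:H-}. On $\sH$ we have $X=0$ and $\tilde X=\nu^{2s}\partial_U^s\Phi$. Hence
\[
\int_\sH\Phi\,\partial_U\psi'_-=\int_\sH\Phi\,\partial_U^{s+1}X'=\frac{(-1)^s}{\nu^{2s}}\int_\sH\tilde X\partial_UX' .
\]
On $\sI_-$ put $\Xi=\sy(f)$. Then $Y=\mu\cL\Xi$ and $\tilde Y=L_-\Xi$, and
\[
\int_{\sI_-}\Phi\,\partial_v\psi'_-=\frac{(-1)^s}{4^s}\int_{\sI_-}\Xi\,\partial_v\big(L_-Y'-\mu\cL\tilde Y'\big)=\frac{(-1)^s}{4^s}\int_{\sI_-}\big(\tilde Y\partial_vY'+Y\partial_v\tilde Y'\big).
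\]
In both cases \eqref{eq:start} becomes \eqref{eq:sigmab}.
\end{proof}

\subsection{General observables}

\begin{theorem}\label{thm:cons}
We have $\sigma(F,F')=\sigma_\partial(F,F')$ for all $F,F'\in\cO$.
\end{theorem}

\begin{proof}
We may assume that $F'$ is real. Define a real distribution $\gamma$ on $\cM$ by
\[
\IP{F,\gamma}=\sigma(F,F')-\sigma_\partial(F,F'),\qquad F\in\Gamma_c(\cM;V_s).
\]
Both terms vanish for $F\in P\Gamma_c$, so $P\gamma=0$. Proposition~\ref{prop:Tobs} gives $\cT_\pm\gamma=0$, and since $\gamma$ is real, $\Psi(\gamma)=0$. By Proposition~\ref{prop:rigid}, $\gamma=\dot g+Kw$ with $\dot g\in\cC_s$. Hence $\IP{F,\gamma}=\IP{F,\dot g}$ for $F\in\cO$.

By Lemma~\ref{lem:charges}, $\sigma(F_\sZ,F')=0$ and the boundary data of $F_\sZ$ vanish. So $\IP{F_\sZ,\dot g}=0$ for all $\sZ$, and therefore $\dot g=0$.
\end{proof}

\section{The Unruh state}\label{sec:Unruh}

\subsection{Definition and positivity}
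For a spin-weighted function $X$ on $\rr\times\Sp$, let $\pi X$ be the restriction of $k^{1/2}\hat X(k,\omega)$ to $k>0$, viewed as an element of $L^2(\rr_+\times\Sp)$. The Fourier transform is taken in $U$ on $\sH$ and in $v$ on $\sI_-$. On $\sI_-$ we have $\|\pi Y\|\le\|Y\|+\|\partial_vY\|$.

On $\sH$, let $X$ be smooth with compact support in $\{U<0\}$. Its Fourier transform $\mathcal F_uX$ in $u$, at fixed $\varphi_+$, satisfies the standard identity \cite{DMP}, \cite[Section 10.2]{HK}
\begin{equation}\label{eq:thermal}
\|\pi X\|^2=\int_\rr\frac{k}{1-e^{-2\pi k/\kappa_+}}\,\|\mathcal F_uX(k)\|^2_{L^2(\Sp)}\,\dd k .
\end{equation}
So $\pi$ extends continuously to $H^1(\rr_u;L^2(\Sp))$, and so does the form $\int X\partial_UX'$. By Corollary~\ref{cor:xy}, $\sx(f)$ is the sum of an element of this space and a smooth function of compact support. Therefore $\pi\sx$ and $\pi\sy$ are continuous linear maps from test sections on $\cM$ into Hilbert spaces.

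\begin{definition}\label{def:Unruh}
For $F,F'\in\Gamma_c(\cM;V_s)$ let
\[
\sk F=\big(\sqrt{2c_\sH}\,\pi X,\ \sqrt{2c_\sH}\,\pi\tilde X,\ \sqrt{2c_\sI}\,\pi Y,\ \sqrt{2c_\sI}\,\pi\tilde Y\big),\qquad \lambda(F,F')=(\sk\bar F\,|\,\sk F').
\]
The \emph{Unruh state} $\omega_U$ is the quasi-free state on $\cA_s$ with vanishing one-point function and two-point function $\lambda|_{\cO\times\cO}$.
\end{definition}

Thus both helicities are in the vacuum for the affine parameter $v$ on $\sI_-$, and in the vacuum for the affine parameter $U$ on $\sH$. By \eqref{eq:thermal}, the horizon part is thermal at the Hawking temperature when seen from $\MI$.

\begin{theorem}\label{thm:state}
The state $\omega_U$ is well defined and satisfies Theorem~\ref{thm:main}(1).
\end{theorem}

\begin{proof}
Clearly $\lambda(\bar F,F)=\|\sk F\|^2\ge0$, and $\sk$ vanishes on $P\Gamma_c$. With $D=\ii\partial_U$, the horizon part of $\lambda(F,F')$ is
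\[
2c_\sH\int_\sH\big(\tilde X\,D1_{\rr_+}(D)X'+X\,D1_{\rr_+}(D)\tilde X'\big),
\]
and the part from $\sI_-$ is analogous. The transpose of $D1_{\rr_+}(D)$ is $-D1_{\rr_-}(D)$. Hence
\[
\lambda(F,F')-\lambda(F',F)=\ii\sigma_\partial(F,F').
\]
By Theorem~\ref{thm:cons}, this equals $\ii\sigma(F,F')$ on $\cO$. So $\lambda$ defines a quasi-free state.

The flows of $\partial_t$ and $\partial_\varphi$ act on $Y$ by translations and rotations. They act on $X$, which has boost weight zero, by dilations of $U$ and rotations. These operations preserve $\|\pi\,\cdot\|$. Finally, $\sk F_\sZ=0$ by Lemma~\ref{lem:charges}.
\end{proof}

\begin{remark}
Composing $\omega_U$ with the automorphism $\hat h(F)\mapsto\hat h(F)+\IP{F,\dot g}$, for real $\dot g\in\cC_s$, gives states with any prescribed values of the charges. Their two-point functions differ from that of $\omega_U$ by smooth terms.
\end{remark}

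\subsection{Restriction to the Teukolsky algebra}\label{sec:HK}
The physical phase space of \cite[Section 4.6]{HK} consists of the pairs $\phi=(\phi_s,A_s\Theta)$. Here $\Theta$ is a space-compact solution of $\tilde T_{-s}\Theta=0$, $\phi_s=\tilde R_+\Theta$, and $A_s$ is the angular operator of \eqref{eq:As} in the Kinnersley tetrad. The physical algebra has generators $\Phi(\phi)$ and $\Phi^*(\phi)$. The state of \cite[Section 9]{HK} has the two-point function
\begin{equation}\label{eq:HK}
w^+(\phi,\phi')=4\nu^{2s}(r_+^2+a^2)\,(\pi\partial_U^s\phi_s^\sH\,|\,\pi\partial_U^s\phi_s'^\sH)+4^{s+1}(\pi\partial_v^s\Theta^\sI\,|\,\pi\partial_v^sA_s\Theta'^\sI).
\end{equation}
Its second two-point function $w^-$ is given by the same formula with negative frequencies.

\begin{proposition}\label{prop:HK}
Write $\phi_s=E_sf$ and put $F_\phi=\sqrt2\,\cT_-^tf$. Then $\Phi^*(\phi)\mapsto\hat h(F_\phi)$ defines a $*$-homomorphism into $\cA_s$, and it pulls $\omega_U$ back to the state of \cite{HK}.
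\end{proposition}

\begin{proof}
Since $\cT_-^tT_s=P\cS_-^t$, the element $\hat h(F_\phi)$ does not depend on the choice of $f$. By \eqref{eq:H-} and \eqref{eq:Rtrace}, the data of $F_\phi$ are
\[
X=0,\qquad \tilde X=\sqrt2\,\nu^{2s}\partial_U^s\phi_s^\sH,\qquad Y=\mu\cL\Xi,\qquad \tilde Y=L_-\Xi,\qquad\text{where }\ \Xi=\sqrt2\,4^s\partial_v^s\Theta^\sI .
\]
The Hilbert space adjoints of $L_-$ and $\cL$ are $\tilde L_-$ and $-\cL$. It follows that $\lambda(\bar F_\phi,F_{\phi'})$ equals \eqref{eq:HK}, and in the same way $\lambda(F_{\phi'},\bar F_\phi)=w^-(\phi,\phi')$.

Moreover, $\lambda(F_\phi,F_{\phi'})=0$. Indeed, the horizon part vanishes because $X=X'=0$, and the two terms on $\sI_-$ cancel because $L_-$ is symmetric and $\cL$ is skew. Hence the commutation relations and the two-point functions agree.
\end{proof}

\section{The Hadamard property of the Unruh state}\label{sec:Hadamard}

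We use distributions with values in a Hilbert space, as in \cite{SVW}. Let $\su$ be a continuous linear map from test sections into a Hilbert space. We call $(x,\xi)$ \emph{regular} for $\su$ if there is a pseudodifferential operator $Q$ of order zero, with compactly supported kernel and elliptic at $(x,\xi)$, such that
\[
\|\su(Qf)\|\le C_N\|f\|_{H^{-N}}\qquad\text{for all }N .
\]
Let $\Sing(\su)$ be the set of points that are not regular.

By the uniform boundedness principle, $\Sing(\su)$ is the closure of the union of the sets $\Sing((e\,|\,\su))$ over all vectors $e$. So the usual results on elliptic regularity and propagation of singularities \cite{DH} apply. If $\su\circ T=0$ with $T$ normally hyperbolic, then $\Sing(\su)$ is a union of null bicharacteristics. Composition with a differential operator does not enlarge $\Sing(\su)$.

\begin{theorem}\label{thm:S}
We have $\Sing(\sk)\subset\cN^+$. Consequently, $\WF'(\lambda)\subset(\cN^+\cup o)\times(\cN^+\cup o)$.
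\end{theorem}

The second claim follows from the first by the Cauchy--Schwarz inequality. The components of $\sk$ are compositions of differential operators with $\pi\sx$, $\pi\sy$, $\pi\tilde\sx$ and $\pi\tilde\sy$. These maps annihilate the range of the corresponding Teukolsky operator. It therefore suffices to show that each point of $\cN^-$ is regular for them. We do so for $\pi\sx$ and $\pi\sy$. The other two are built from the conjugate operators, and the same proof applies. We write $T$ and $E^-$ without the spin.

\subsection{The exterior}
Let $\sz$ be $\sx$ or $\sy$, restricted to test sections supported in $\MI$. By Corollary~\ref{cor:xy}, it takes values in $L^2(\rr_u\times\Sp)$ or $L^2(\rr_v\times\Sp)$. The flows of $\partial_t$ and $\partial_\varphi$ act unitarily on these spaces. Their generators $\bP=(\bP_t,\bP_\varphi)$ satisfy
\[
\sz(D_tf)=\bP_t\sz(f),\qquad \sz(D_\varphi f)=\bP_\varphi\sz(f),\qquad D_t=\ii\cL,\quad D_\varphi=\ii\partial_\varphi .
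\]
By \eqref{eq:thermal}, $\|\pi\sz(f)\|=\|b_\sz(\bP)\sz(f)\|$, where
\begin{equation}\label{eq:b}
b_\sx(p)^2=\frac{p_t+\Omega p_\varphi}{1-e^{-2\pi(p_t+\Omega p_\varphi)/\kappa_+}},\qquad b_\sy(p)^2=\max(p_t,0).
\end{equation}

Let $\theta_j(t)=\theta_0(t-j)$, $j\in\mathbb Z$, be a partition of unity with $\theta_0\in C_c^\infty(\rr)$. By continuity and invariance, for each compact interval $I\subset(r_+,\infty)$ there is $m$ such that
\begin{equation}\label{eq:sum}
\|\sz(f)\|\le C\sum_j\|\theta_jf\|_{C^m}\qquad\text{if }\supp f\subset\{r\in I\}.
\end{equation}
We extend $\sz$ to all smooth $f$ for which the right-hand side is finite.

\begin{lemma}\label{lem:spectral}
Let $b$ be a polynomially bounded Borel function on $\rr^2$, and let $\su=b(\bP)\sz$. A point $(x,\xi)$ over $\MI$ is regular for $\su$ in each of the following cases.
\begin{enumerate}
\item The covector $\xi$ is not null.
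\item We have $p(\xi)\ne0$, and there is $m$ such that $\|\IP\bP^N\su(f)\|\le C_N\|f\|_{C^m}$ for all $N$ and all $f$ supported in a fixed neighbourhood of $x$.
\item We have $p(\xi)\ne0$, and $b$ is rapidly decreasing in a conic neighbourhood of $p(\xi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Case (1) follows from $\su\circ T=0$. In case (2), $\su\circ(D_t^2+D_\varphi^2)^N$ is a distribution of order $m$ for every $N$, and $D_t^2+D_\varphi^2$ is elliptic at $(x,\xi)$.

In case (3), write $b=b_1+b_2$, with $b_1$ rapidly decreasing and $b_2$ vanishing in a conic neighbourhood of $p(\xi)$. Case (2) applies to $b_1$. Choose a symbol $c$ of order zero on $\rr^2$ that equals one on $\supp b_2$ and vanishes for large $p$ in a smaller conic neighbourhood of $p(\xi)$. Then
\[
b_2(\bP)\sz(Qf)=b_2(\bP)\sz\big(c(D_t,D_\varphi)Qf\big).
\]
Let $Q$ be microlocalized close to $(x,\xi)$. Then $c(D_t,D_\varphi)Q$ maps each $H^{-N}$ continuously into smooth sections that have compact support in $r$ and decrease rapidly in $t$ with all derivatives. The claim follows from \eqref{eq:sum}.
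\end{proof}

\begin{proposition}\label{prop:ext}
Every $(x,\xi)\in\cN^-$ with $x\in\MI$ is regular for $\pi\sx$ and $\pi\sy$.
\end{proposition}

\begin{proof}
If $\xi(\sZ_\sH)<0$, the claim for $\pi\sx$ follows from \eqref{eq:b} and Lemma~\ref{lem:spectral}(3). If $\xi(\partial_t)<0$, the same is true for $\pi\sy$. In the remaining cases, Lemma~\ref{lem:barrier} provides a barrier $r_1$. It separates $x$ from the boundary component on which $\sz$ takes its values.

A null covector cannot annihilate a timelike vector. By compactness, there are therefore an open interval $I\ni r_1$, with $r(x)\notin\bar I$, and a closed conic neighbourhood $\Gamma$ of $p(\xi)$, such that
\begin{equation}\label{eq:noNull}
p(\eta)\notin\Gamma\qquad\text{for every null covector $\eta$ over }\{r\in I\}.
\end{equation}
By Lemma~\ref{lem:spectral}(3), it suffices to prove that $(x,\xi)$ is regular for $\su=(1_\Gamma b_\sz)(\bP)\sz$.

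Put $\su_N=\IP\bP^N\su$. By \eqref{eq:noNull} and parts (1) and (3) of Lemma~\ref{lem:spectral}, all points over $\{r\in I\}$ are regular for $\su_N$. Together with time translation invariance, this gives
\begin{equation}\label{eq:smooth}
\|\su_N(\theta_jf')\|\le C_N\|\theta_jf'\|_{C^0},
\end{equation}
uniformly in $j$, for $f'$ supported over a fixed compact subinterval of $I$.

Choose a smooth function $\chi(r)$, with $\chi'$ compactly supported in $I$, that vanishes on the side of $x$ and equals one on the other side. Let $f$ be supported near $x$, and put $f'=[T,\chi]E^-f$. Then $T(\chi E^-f)=f'$, and $\chi E^-f$ has future compact support. Hence
\[
\chi E^-f=\sum_jE^-(\theta_jf').
\]
The sections $E^-f$ and $\chi E^-f$ have the same trace on the boundary component in question. The $j$-th term has its trace in $\{u\le j+C\}$ or $\{v\le j+C\}$, and it vanishes for large $j$. The antiderivatives in \eqref{eq:xy} preserve such supports. Thus
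\[
\sz(f)=\sum_j\sz(\theta_jf'),
\]
and the sum is locally finite. It also converges in $L^2$, by \eqref{eq:sum} and Theorem~\ref{thm:decay}(1). That theorem gives $\|\theta_jf'\|_{C^0}\le C\IP j^{-2}\|f\|_{C^m}$ for some $m$. By \eqref{eq:smooth},
\[
\|\IP\bP^N\su(f)\|\le C_N\|f\|_{C^m},
\]
with $m$ independent of $N$. Lemma~\ref{lem:spectral}(2) completes the proof.
\end{proof}

\subsection{Geodesics ending at the horizon}

\begin{proposition}\label{prop:int}
Let $(x,\xi)\in\cN^-$ with $x\in\cM$, and suppose that its null geodesic meets $\sH$. Then $(x,\xi)$ is regular for $\pi\sx$ and $\pi\sy$.
\end{proposition}

\begin{proof}
The geodesic is not a generator of $\sH$. So it crosses $\sH$ transversally and remains in $\{V<0\}$ further to the past. Let $Q$ be microlocalized close to $(x,\xi)$, with kernel supported near $(x,x)$. Let $\Sigma$ be the union of its microsupport and of the null bicharacteristics issuing from it towards the past. The projection of $\Sigma$ meets $\{V\ge0\}$ in a compact set. Choose $\eta\in C_c^\infty(\MK)$ equal to one near this set and near the supports of all $Qf$.

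Let $\phi=E^-Qf$ on $\MK$. For $f\in H^{-N}$ we have $\WF(\phi)\subset\Sigma$. Hence
\[
T\big((1-\eta)\phi\big)=-[T,\eta]\phi
\]
has compact support, and its singular support lies in a fixed compact subset of $\{V<0\}$. A cutoff in $V$ splits it as $f_1+f_2$, where $f_2$ is supported in $\{V<0\}$ and $f\mapsto f_1$ is continuous from each $H^{-N}$ to $\Gamma_c(\MK)$. Since $\{V<0\}$ is a past set,
\[
\phi=\eta\phi+E^-f_1\qquad\text{near }\{V\ge0\}.
\]

Let $f$ now be smooth, and let $\mathrm I$ denote integration from $-\infty$. The functions $\sx(Qf)$ and $\sy(Qf)$ vanish beyond a value of $U$ or $v$ that is independent of $f$. Let $\vartheta$ be a cutoff that equals one up to this value and vanishes for large arguments. By Proposition~\ref{prop:moments},
\[
\sy(Qf)=\vartheta\,\mathrm I^s(E^-f_1)^\sI,\qquad \sx(Qf)=\vartheta\,\mathrm I^s(E^-f_1)^\sH+\vartheta\,\mathrm I^s(\eta\phi)^\sH .
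\]
By Corollary~\ref{cor:xy}, $\pi$ of each term containing $f_1$ is bounded by $C\|f_1\|_{C^m}\le C_N\|f\|_{H^{-N}}$.

Over $\sH$, the covectors in $\Sigma$ are past directed, null and not conormal. So they are negative on $\partial_U$. The trace $(\eta\phi)^\sH$ is therefore defined for $f\in H^{-N}$, has compact support, and has its wavefront set in a fixed closed cone contained in $\{\xi_U<0\}$. The same holds for $\vartheta\,\mathrm I^s(\eta\phi)^\sH$. For $\xi_U\neq0$ this follows from the ellipticity of $\partial_U$, and for $\xi_U=0$ from propagation along $\partial_U$ out of the region $U\ll0$. So the Fourier transform of this distribution decreases rapidly on $\{\xi_U\ge0\}$. All these operations are continuous \cite[Section 8.2]{Hormander}, and hence
\[
\|\pi\,\vartheta\,\mathrm I^s(\eta\phi)^\sH\|\le C_N\|f\|_{H^{-N}}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:S}]
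By \eqref{eq:geod}, the geodesic of a point of $\cN^-$ meets $\MI$ or $\sH$. In the first case use Proposition~\ref{prop:ext} and propagation of singularities. In the second use Proposition~\ref{prop:int}.
\end{proof}

\subsection{The gauge-fixed two-point function}
The bidistribution $\lambda$ solves the equation for $P$ rather than $\sD$, and it has the right commutator only on $\cO$. To correct this we need a right inverse of $\delta$. For $s=2$ we reduce its construction to the scalar case, by a method used in \cite{Khavkine}.

\begin{lemma}\label{lem:B}
There is a continuous linear map $B:\Gamma_c(\cM;V_{s-1})\to\Gamma_c(\cM;V_s)$ such that $\delta Bw=w$ whenever $w$ is orthogonal to $\Ker K$. It is the sum of a properly supported pseudodifferential operator and an operator with smooth kernel.
\end{lemma}

\begin{proof}
We first find a continuous map $B_1$ with the first property. For $s=1$ this is the Poincar\'e lemma with compact supports in top degree on $\cM\simeq\rr^2\times\Sp$. A continuous linear solution operator is obtained by integrating in the two flat variables and inverting the Laplacian on $\Sp$.

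Let $s=2$, let $\sZ_\alpha$ be a basis of the Killing fields, and let $\mathcal R$ be the curvature of the connection $\cD$ in \eqref{eq:prol}. Differentiating \eqref{eq:prol} shows that each $(\cD^k\mathcal R)jw'$ is a differential operator applied to $Kw'$. By analyticity, the common kernel of all $\cD^k\mathcal R$ at a point is spanned by the $j\sZ_\alpha$ \cite{Nomizu}. These sections are pointwise independent. So near each point, finitely many of the $\cD^k\mathcal R$ already have this common kernel. Choosing a complementary subbundle and a partition of unity, we obtain
\[
jw'=\sum_\alpha c_\alpha(w')\,j\sZ_\alpha+A'(Kw'),
\]
with differential operators $c_\alpha$ and $A'$ of locally finite order. Applying $\cD$ and \eqref{eq:prol} gives $\dd c_\alpha(w')=A_\alpha(Kw')$ for further differential operators $A_\alpha$.

If $w$ is orthogonal to all $\sZ_\alpha$, the case $s=1$ gives $g(w,\sZ_\alpha)=\nabla^a\beta_{\alpha,a}$. Here $\beta_\alpha$ is compactly supported and depends linearly and continuously on $w$. With $A''$ the first component of $A'$, we get
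\[
\IP{w,w'}=\Big\langle A''^tw-\sum_\alpha A_\alpha^t\beta_\alpha,\;Kw'\Big\rangle\qquad\text{for all }w' .
\]
Since $K^t=-2\delta$, this defines $B_1$.

In both cases $\delta$ has surjective principal symbol. So $\delta B_0=1-S$ for a properly supported pseudodifferential operator $B_0$ and a properly supported smoothing operator $S$. If $w$ is orthogonal to $\Ker K$, then so is $Sw$. We take $B=B_0+B_1S$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Parts (1) and (3) are Theorem~\ref{thm:state} and Proposition~\ref{prop:HK}. We prove (2). For a bidistribution $H$ write $H^t(F,F')=H(F',F)$. Fix $\chi\in C^\infty(\cM)$ that vanishes in the past of one Cauchy surface and equals one in the future of another.

\emph{Step 1: a bisolution with the right commutator.} The operator $J=-[\sD,\chi]G$ acts on $\Gamma_c$ and satisfies $GJ=G$ and $J\sD=0$. Let $Q$ be a properly supported pseudodifferential operator of order zero that is microlocally one near $\cN^+$ and zero near $\cN^-$. Put $H_1(F,F')=\ii\sigma(F,QJF')$. This is a bisolution for $\sD$, and
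\[
\WF'(H_1)\subset\cN^+\times\cN^+,\qquad \WF'(H_1-\ii\sigma)\subset\cN^-\times\cN^- .
\]
So $H=\frac12\big(H_1+(H_1-\ii\sigma)^t\big)$ is a bisolution with $H-H^t=\ii\sigma$ and $\WF'(H)\subset\cN^+\times\cN^+$.

\emph{Step 2: changing the gauge of $\lambda$.} The operators
\[
C=\chi G_0^-+(1-\chi)G_0^+,\qquad J_0=1-\sD_0C
\]
act on $\Gamma_c(\cM;V_{s-1})$, with $C\sD_0=1$ and $J_0\sD_0=0$. Let
\[
\cO'=\{F\in\Gamma_c(\cM;V_s):\delta F\in\sD_0\Gamma_c\}=\Ker(J_0\delta).
\]
This space contains $\cO$, $K\Gamma_c$ and $\sD\Gamma_c$. The operator $\Pi_0=1-KC\delta$ is the identity on $\cO$ and satisfies
\[
\Pi_0K=0,\qquad \Pi_0\sD=P,\qquad \delta\Pi_0=J_0\delta .
\]
Hence $\lambda_1(F,F')=\lambda(\Pi_0F,\Pi_0F')$ is a bisolution for $\sD$. It vanishes if either argument lies in $K\Gamma_c$, and it equals $\lambda$ on $\cO\times\cO$.

For $F'\in\cO'$ we have $\IP{Kw,GF'}=-s\IP{w,G_0\delta F'}=0$. Since $\Pi_0$ maps $\cO'$ into $\cO$ and changes its argument by an element of $K\Gamma_c$, it follows that
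\begin{equation}\label{eq:ccr1}
\lambda_1-\lambda_1^t=\ii\sigma\qquad\text{on }\cO'\times\cO' .
\end{equation}

\emph{Step 3: a smooth correction.} For every $F$, the section $J_0\delta F=\delta F-\sD_0C\delta F$ is orthogonal to $\Ker K$. So $\Pi=1-BJ_0\delta$ satisfies $\delta\Pi F=\sD_0C\delta F$. It is thus a projection of $\Gamma_c$ onto $\cO'$. Define
\[
W(F,F')=(\lambda_1-H)(\Pi F,\Pi F'),\qquad \Lambda=H+W .
\]
By \eqref{eq:ccr1}, $W$ is symmetric.

The maps $\Pi_0$ and $\Pi$ send sections supported in a fixed compact set to sections supported in a fixed compact set. They are composed of Green operators, pseudodifferential operators and operators with smooth kernel. Their wavefront relations therefore consist of diagonal points and of pairs on a common null bicharacteristic. By Theorem~\ref{thm:S} and \cite[Theorem 8.2.14]{Hormander},
\[
\WF'(W)\subset(\cN^+\cup o)\times(\cN^+\cup o).
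\]
Since $W=W^t$, the same holds with $\cN^-$ in place of $\cN^+$. So $W$ is smooth.

It follows that $\WF'(\Lambda)\subset\cN^+\times\cN^+$ and $\Lambda-\Lambda^t=\ii\sigma$. As $\Pi\sD=\sD$, the kernel $W$ is a bisolution, and so is $\Lambda$. Finally, $\Lambda=\lambda_1$ on $\cO'\times\cO'$. Thus $\Lambda$ agrees with $\lambda$ on $\cO\times\cO$ and vanishes on $K\Gamma_c\times\cO$ and on $\cO\times K\Gamma_c$. This proves \eqref{eq:main}.
\end{proof}

\end{document}
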